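\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\su}{s^{\uparrow}}
\newcommand{\sd}{s^{\downarrow}}
\newcommand{\br}{\mathrm{br}}
\DeclareMathOperator*{\argmax}{arg\,max}

\title{Graphon games beyond sampling:\\ Robust equilibria and the value of network data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Graphon games allow a planner to predict behavior and design interventions from aggregated relational data, provided that the network is sampled from the graphon. In this paper we determine what such data imply without any model of link formation and without uniqueness of equilibrium. For every game of strategic complements among finitely many communities, we identify two graphon equilibria such that every network matching the data has an equilibrium in which almost all agents play between them. No smaller interval has this property. For finite action sets and bilateral payoffs, the endpoints are found by linear programs whose size does not depend on the population. We next compute the exact worst-case value of network data for targeted interventions. Finally, we characterize the equilibria that are robust to incomplete information, in the sense of Kajii and Morris, in generic supermodular games with any finite number of actions. Such a characterization was known for two actions. We show that a monotone potential is necessary for robustness under diminishing marginal returns, but not in general.
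\end{abstract}

\section{Introduction}

A planner who wants to influence behavior in a large network rarely knows who is linked to whom. She can more easily collect \emph{aggregated relational data} (ARD), which record how many neighbors each agent has in each community (Breza et al., 2020). Parise and Ozdaglar (2023) showed how to work with such data. One fits a block graphon, solves a low dimensional \emph{graphon game}, and applies its equilibrium or its optimal intervention to the actual population. They proved that this procedure is asymptotically correct when links are drawn independently from the graphon and best responses form a contraction.

Both hypotheses exclude cases of central interest. Social networks are clustered by geography and by traits that the planner does not observe, and ARD cannot distinguish such networks from sampled ones. Contraction rules out tipping and coordination failure, which are often the reasons to intervene. When both hypotheses fail, the graphon can mislead. A strict graphon equilibrium may have no counterpart in the actual network, and an intervention that is optimal for the graphon may forgo all the available welfare.

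We therefore ask two questions. Which graphon predictions hold on \emph{every} network that matches the data? How much can a planner gain by learning the network? We answer both exactly for games of strategic complements. The answers use a finite dimensional object that we call a \emph{wave}. A wave specifies a distribution over the orders in which the two ends of a link raise their actions, in such a way that each agent is willing to take each of her steps.

\subsection{Detailed contributions}

Our first contribution is an exact description of what ARD predict (Theorem~\ref{thm:main}). Let $\su$ be the highest profile reached by an upward wave from the lowest actions, and let $\sd$ be the lowest profile reached by a downward wave from the highest actions. Then $\sd\le\su$. Every game that matches the data up to an error $\varepsilon$ has an exact Nash equilibrium in which all but a fraction $O(\varepsilon)$ of the agents play in $[\sd,\su]$. This holds for networks of any density and any degree of clustering. Conversely, there are games matching the data in which every equilibrium lies above $\su$, and others in which every equilibrium lies below $\sd$. Hence a graphon equilibrium survives on all networks if and only if no wave starts from it. We extend the result to continuous strategies and to strategic substitutes.

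Our second contribution concerns interventions (Theorem~\ref{thm:value}). The value $V^0$ of the graphon intervention is guaranteed on every network with large degrees that matches the data. The highest value attainable on any such network is the value $V^+$ of a convex program over waves. The worst-case loss from not knowing the network is exactly $V^+-V^0$, and graphon interventions minimize it.

Our third contribution concerns a problem posed by Kajii and Morris (1997): which equilibria of a finite game survive every small departure from complete information? Morris and Ui (2005) proved that, in supermodular games, it suffices to maximize a monotone potential. Oyama and Takahashi (2020) proved the converse for generic games with two actions per player. To our knowledge the case of more actions has remained open. We show that in generic supermodular games an equilibrium is robust if and only if no wave starts from it (Theorem~\ref{thm:km}). This condition yields a monotone potential when marginal returns are diminishing. In general it does not: we exhibit an open set of $4\times2\times2$ supermodular games whose robust equilibrium is not singled out by any monotone or generalized potential (Theorem~\ref{thm:mp}).

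\subsection{Related literature}

Rokade and Parise (2023) and Otsuka (2025) study graphon games with multiple equilibria. They identify graphon equilibria with limits of approximate equilibria on networks that are sampled from, or converge to, the graphon. Klopp and Noskov (2025) estimate the graphon in order to solve the intervention problem of Galeotti et al.\ (2020), and Neuman and Tuschmann (2026) treat sparse networks through their local limits. Akbarpour et al.\ (2018) bound the value of network data for seeding a simple contagion in random graphs. We fix the aggregated data and leave the rest of the network unrestricted.

The study of contagion across all networks begins with Morris (2000), who showed that a risk dominated action cannot spread. P\k{e}ski (2021) identifies the outcome that survives on all fine networks in binary coordination games with independent payoff shocks. Our formula for scalar strategies (Theorem~\ref{thm:cont}(c)) is a counterpart of his for several communities, although he obtains his negative result without perturbing payoffs. Oyama and Takahashi (2015) give sufficient conditions for contagion and uninvadability with many actions. The parallel between networks and information structures is due to Morris (1997).

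With two actions, our wave inequalities are the sequential obedience conditions of Oyama and Takahashi (2020) and Morris et al.\ (2023, 2024); see Oyama and Takahashi (2024) for nongeneric games. From this line of work we take the use of duality and the idea of assigning arrival times to agents. With more actions an agent moves several times, and the gaps between her moves reveal what her neighbors are doing. We remove this information with a theorem of Jakobsen (2015), which Jakobsen et al.\ (2016) used to time extensive form games. The proof that $\sd\le\su$ adapts the monotone equilibrium construction of Frankel et al.\ (2003). Gossner and Veiel (working paper; see also Veiel, 2025) give a finite description of the rationalizable outcomes of a finite game across all common priors. Our linear programs are close to that description in spirit, but they address the survival of equilibria.

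\subsection{Organization}

Section~\ref{sec:model} presents the model and Section~\ref{sec:waves} introduces waves. Section~\ref{sec:main} contains the main theorem and Section~\ref{sec:ext} its extensions. Sections~\ref{sec:int} and~\ref{sec:km} treat interventions and incomplete information, and Section~\ref{sec:conc} concludes. Appendix~\ref{app:tools} develops the correspondence between waves and networks. Appendix~\ref{app:proofs} contains the remaining proofs.

\section{Graphon games and aggregated data}\label{sec:model}

\subsection{Recap on graphon games}

There are $K$ communities with sizes $\pi_k>0$ that sum to one. A \emph{block graphon} is a symmetric nonnegative $K\times K$ matrix $W$, which we assume has no zero row. It prescribes that an agent of community $k$ has total link weight $D_{kl}:=W_{kl}\pi_l$ to community $l$.

The action set $A_k$ of community $k$ is a finite sublattice of $\R^n$, for example a finite set of effort levels. The \emph{local aggregate} $z=(z_l)$ of an agent of community $k$ lists the distribution $z_l$ of the actions of her neighbors in each community $l$ with $W_{kl}>0$. Aggregates are ordered by first order stochastic dominance. Her payoff from action $a$ is $U_k(a,z)$.

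\begin{assumption}[Complementarities]\label{ass:comp}
The function $U_k(a,z)$ is continuous in $z$ and supermodular in $a$. For $a'\ge a$, the difference $U_k(a',z)-U_k(a,z)$ is nondecreasing in $z$.
\end{assumption}

This assumption is maintained except in Section~\ref{sec:subs}. It places no bound on the strength of network effects. In Parise and Ozdaglar (2023), payoffs depend on $z$ only through $\bar z:=\sum_l D_{kl}\,\mathrm{mean}(z_l)$.

A \emph{profile} is an element $s\in\prod_kA_k$. It is a \emph{graphon equilibrium} if each $s_k$ maximizes $U_k(\cdot,z)$ when each $z_l$ is the point mass at $s_l$. We denote the lowest and highest profiles by $\underline a$ and $\overline a$, and the sum of the coordinates of an action $a$ by $h(a)$. A \emph{subsidy} $\eta\in\R$ adds $\eta h(a)$ to the payoff from action $a$.

\subsection{Networks that match the data}

A network consists of $N$ agents, a community $k(i)$ for each agent $i$, and a symmetric nonnegative matrix $P$ with zero diagonal. Community $k$ has $N_k$ members. The ARD of agent $i$ are the numbers $d_{il}:=\sum_{j:k(j)=l}P_{ij}$. When the agents play $a=(a_j)$, her aggregate $z_{il}(a)$ gives mass $P_{ij}/d_{il}$ to $a_j$ for each $j$ in community $l$. If $d_{il}=0$, it is an arbitrary fixed distribution.

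\begin{definition}[Consistency]\label{def:cons}
A network is \emph{$\varepsilon$-consistent} if
\[
\sum_k\Big|\frac{N_k}{N}-\pi_k\Big|+\frac1N\sum_{i}\sum_l|d_{il}-D_{k(i)l}|\le\varepsilon .
\]
A game with payoffs $u_i$ on such a network is \emph{$\varepsilon$-consistent} if all but $\varepsilon N$ agents satisfy $|u_i(a)-U_{k(i)}(a_i,z_i(a))|\le\varepsilon$ for every $a$. The remaining agents are called \emph{exceptional}, and their payoffs are arbitrary.
\end{definition}

For instance, if $K=1$ and $W=1$, every $d$-regular graph with link weights $1/d$ is $0$-consistent. Since payoffs need only be close to $U_k$, the definition accommodates both local averages and sums normalized by the expected degree.

Our negative results use a mild departure from the sampling model. A \emph{refinement} of $W$ splits each community into finitely many hidden blocks $\beta$ of sizes $\pi'_\beta$. It specifies a block graphon $W'$ with $\sum_{\beta'\subset l}W'_{\beta\beta'}\pi'_{\beta'}=D_{kl}$ for every block $\beta$ of community $k$. In a \emph{sampled network}, agents draw their blocks independently from $\pi'$. Each pair is then linked independently with probability $\kappa_NW'_{\beta\beta'}$, and each link has weight $1/(\kappa_NN)$. Here $\kappa_N$ is any sequence with $\kappa_N\max W'\le1$ and $\kappa_NN/\log N\to\infty$. ``With high probability'' means with probability tending to one as $N\to\infty$.

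\begin{definition}[Robustness]
A profile $s$ is \emph{robust} if for every $\delta>0$ there is $\varepsilon>0$ such that every $\varepsilon$-consistent game has a Nash equilibrium in which all but $\delta N$ agents $i$ play $s_{k(i)}$.
\end{definition}

Equilibria of finite games may be mixed. When we say that an agent plays in a set, we mean that she does so with probability one.

\section{Waves}\label{sec:waves}

\subsection{Waves: Definition}

Each unordered pair $\{k,l\}$ with $W_{kl}>0$ is a \emph{link type} $e$. It has two \emph{seats}, one for each end. A seat $\sigma$ has a link type $e(\sigma)$ and a community $k(\sigma)$, and $S_k$ is the set of seats of community $k$. We write the aggregate as $z=(z_\sigma)_{\sigma\in S_k}$, where $z_\sigma$ is the distribution of the action in the other seat of $e(\sigma)$. Within a community, $z_k$ is understood as the average of $z_\sigma$ over the two seats of $\{k,k\}$.

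Fix a starting profile $s$. A \emph{path} of community $k$ is a chain $s_k=p_0<p_1<\dots<p_m$ in $A_k$, with $m\ge0$. A \emph{history} $\gamma$ of type $e$ is a finite sequence of action profiles for the seats of $e$. It starts from $s$, and each step raises the action of exactly one seat. Paths and histories with no steps are \emph{trivial}. There are finitely many histories.

\begin{definition}[View]
A \emph{view} of community $k$ with path $p$ is a family $y=(y_\sigma)_{\sigma\in S_k}$, where $y_\sigma$ is a distribution over the histories of type $e(\sigma)$ in which $\sigma$ follows $p$. Let $z^t_\sigma(y)$ be the distribution under $y_\sigma$ of the action in the other seat when $\sigma$ takes its $t$-th step. The view is \emph{obedient} if
\begin{equation}\label{eq:obey}
U_k(p_t,z^t(y))\ge U_k(b,z^t(y))\qquad\text{for all }1\le t\le m\text{ and }p_{t-1}\le b<p_t .
\end{equation}
\end{definition}

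A view records what one agent sees on her links while actions rise through the network. A wave requires that these records fit together across the two ends of each link.

\begin{definition}[Wave]
An \emph{upward wave from $s$} consists of a distribution $\rho_e$ over the histories of each link type $e$, such that for each $k$ the family $(\rho_{e(\sigma)})_{\sigma\in S_k}$ is a finite convex combination $\sum_r\alpha_ry^r$ of obedient views of community $k$.
\end{definition}

We take all $\alpha_r>0$, call the indices $r$ \emph{roles}, and denote by $x^r$ the last action on the path of role $r$. The wave \emph{ends at} $s'$ if $x^r=s'_k$ for all roles $r$ of each community $k$. It is \emph{nontrivial} if some role takes a step. Downward waves are defined by reversing all orders.

\begin{remark}[Bilateral payoffs]\label{rem:lp}
Suppose that $U_k(a,z)=\sum_{\sigma\in S_k}\E_{z_\sigma}g_\sigma(a,\cdot)$, so that payoffs are sums over links. Views with the same path can then be merged, and waves form a polytope. The first constraint is that each path has the same probability in all seats of its community. The second is that, for all $k,p,t$ and $p_{t-1}\le b<p_t$,
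\begin{equation}\label{eq:lp}
\sum_{\sigma\in S_k}\ \sum_{\gamma:\ \sigma\text{ follows }p}\rho_{e(\sigma)}(\gamma)\,\big[g_\sigma(p_t,\gamma^t_{-\sigma})-g_\sigma(b,\gamma^t_{-\sigma})\big]\ge0 ,
\end{equation}
where $\gamma^t_{-\sigma}$ is the action in the other seat at the $t$-th step of $\sigma$. For action sets of bounded size there are $O(K^2)$ variables.
\end{remark}

\begin{example}[Threshold game]\label{ex:thr}
Let $K=1$, $A=\{0,1\}$ and $U(a,z)=a(z(1)-q)$ with $0<q<1$. On each link at most one end moves second, so a mover sees on average at most half of her neighbors move before her. A fair coin for the order attains this bound. Hence a nontrivial upward wave starts from $0$ if and only if $q\le1/2$. This is the bound of Morris (2000).
\end{example}

\subsection{Waves: Properties}

The absence of waves has a dual certificate. It is a system of transfers under which every obedient mover gains although no link generates a surplus.

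\begin{proposition}[Certificate]\label{prop:cert}
No nontrivial upward wave starts from $s$ if and only if there are numbers $\phi_\sigma(\gamma)$, equal to zero when $\sigma$ does not move in $\gamma$, such that
\begin{equation}\label{eq:cert}
\sum_{\sigma\in e}\phi_\sigma(\gamma)\le0\qquad\text{and}\qquad\langle\phi,y\rangle:=\sum_{\sigma\in S_k}\E_{y_\sigma}\phi_\sigma\ge1
\end{equation}
for every history $\gamma$ of every type $e$, and for every obedient view $y$ of every community $k$ with a nontrivial path.
\end{proposition}

\begin{proposition}[Extreme waves]\label{prop:ext}
Among the profiles at which an upward wave from $\underline a$ ends there is a largest one, $\su$. It is also the smallest profile from which no nontrivial upward wave starts. Symmetrically, there is a smallest profile $\sd$ at which a downward wave from $\overline a$ ends, and it is the largest profile from which no nontrivial downward wave starts. Both are graphon equilibria, and $\sd\le\su$.
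\end{proposition}

To compute $\su$, start from $s=\underline a$. While a nontrivial upward wave starts from $s$, replace each $s_k$ by the join of the endpoints of its roles. By Lemma~\ref{lem:compose} the iterates stay below $\su$, so the procedure stops at $\su$. With bilateral payoffs it solves at most $\sum_k|A_k|$ linear programs.

\section{Equilibria on arbitrary networks}\label{sec:main}

\begin{theorem}[Robust interval]\label{thm:main}
Suppose that Assumption~\ref{ass:comp} holds.
\begin{enumerate}
\item[(a)] There is a constant $C$, depending only on the graphon game, such that every $\varepsilon$-consistent game has a Nash equilibrium in which all but $C\varepsilon N$ agents $i$ play in $[\sd_{k(i)},\su_{k(i)}]$.
\item[(b)] For every $\varepsilon>0$ there is a refinement of $W$, with payoffs for its blocks that satisfy Assumption~\ref{ass:comp}, for which the following holds with high probability. The sampled game is $\varepsilon$-consistent, and in each of its Nash equilibria every agent $i$ plays at least $\su_{k(i)}$. The same is true, for another refinement, with ``at most $\sd_{k(i)}$''.
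\end{enumerate}
\end{theorem}

\begin{corollary}[Robust equilibria]\label{cor:robust}
A profile $s$ is robust if and only if $\sd=s=\su$. This holds if and only if no nontrivial upward or downward wave starts from $s$. In particular, at most one profile is robust.
\end{corollary}

For part (a), we start all agents at $\su$, send the exceptional ones to their highest action, and let the others respond upward. We then add up the transfers in \eqref{eq:cert} over all links. Every responding agent gains, and only the exceptional agents and the errors in the data can pay for these gains. So few agents move. The symmetric argument below $\sd$ produces a box of action profiles that is closed under best responses.

For part (b), we turn a wave into a network. A hidden block is a role together with the dates of its steps, and blocks are linked when their dates interleave as the wave prescribes. The difficulty is that obedience must hold for every block, although the wave guarantees it only on average over dates. We therefore draw the dates so that an agent's own dates carry almost no information about the order of moves on her links. The few blocks for which this fails become the exceptional agents that start the contagion.

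In Example~\ref{ex:thr}, both $0$ and $1$ are strict graphon equilibria. The risk dominant one is robust if $q\ne1/2$, and neither is robust if $q=1/2$.

\section{Extensions}\label{sec:ext}

\subsection{Continuous strategies}

Let strategies lie in $[0,1]^n$, and let the best response of community $k$ be a continuous nondecreasing function $\br_k(\bar z)$. This covers the strongly concave payoffs of Parise and Ozdaglar (2023) when they exhibit complementarities, with no contraction condition. Here we call a game on an $\varepsilon$-consistent network \emph{$\varepsilon$-consistent} if every agent has a continuous best response function and, for all but $\varepsilon N$ agents, this function is within $\varepsilon$ of $\br_{k(i)}(\bar z_i(\cdot))$ in the supremum norm. We consider pure equilibria.

For $n=1$, fix $Z>\max_k\sum_lD_{kl}$. Extend $\br_k$ from the range of $\bar z$ to a continuous nondecreasing map of $[-Z,Z]$ onto $[0,1]$. Set $c_k(a):=\min\{\zeta\in[-Z,Z]:\br_k(\zeta)\ge a\}$ for $a\le1$, and
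\begin{equation}\label{eq:pot}
\Phi(s):=\frac12\sum_{k,l}\pi_k\pi_lW_{kl}s_ks_l-\sum_k\pi_kC_k(s_k),\qquad C_k(a):=\int_0^ac_k .
\end{equation}

\begin{theorem}[Continuous strategies]\label{thm:cont}
There are graphon equilibria $\sd\le\su$ such that the following holds for every $\delta>0$.
\begin{enumerate}
\item[(a)] For small $\varepsilon$, every $\varepsilon$-consistent game has an equilibrium in which all but $\delta N$ agents $i$ play within $\delta$ of $[\sd_{k(i)},\su_{k(i)}]$.
\item[(b)] For every $\varepsilon>0$ there are $\varepsilon$-consistent games in which every equilibrium is at least $\su-\delta$ in each coordinate, and others in which every equilibrium is at most $\sd+\delta$.
\item[(c)] If $n=1$, both $\sd$ and $\su$ maximize $\Phi$. In particular, they coincide if the maximizer is unique.
\end{enumerate}
\end{theorem}

\subsection{Strategic substitutes}\label{sec:subs}

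Return to finite action sets, and let the differences in Assumption~\ref{ass:comp} be nonincreasing in $z$. Form the \emph{doubled game} by splitting each community $k$ into halves $(k,+)$ and $(k,-)$. Link $(k,+)$ to $(l,-)$ with weight $2W_{kl}$, put no links within a side, and reverse the order of actions on the negative side. The doubled game satisfies Assumption~\ref{ass:comp}. Let $s^+$ and $s^-$ be the actions that its profile $\su$ assigns to the two sides.

\begin{proposition}[Substitutes]\label{prop:subs}
We have $s^-\le s^+$, and Theorem~\ref{thm:main}(a) holds with the interval $[s^-,s^+]$. For every $\varepsilon>0$ there are $\varepsilon$-consistent games in which each community splits into two parts of nearly equal size, such that in every equilibrium one part plays at least $s^+$ and the other at most $s^-$. Hence $s$ is robust if and only if $s^-=s=s^+$.
\end{proposition}

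\section{Targeted interventions: The value of network data}\label{sec:int}

A planner assigns to each agent a treatment $\theta_i$ from a finite menu. The agent's payoff is then $U_{k(i)}(a_i,z_i(a),\theta_i)$, which satisfies Assumption~\ref{ass:comp} for each treatment. The menu contains a \emph{seeding} treatment that makes the highest action strictly dominant. The planner expects the smallest equilibrium $a$ to be played and receives
\[
F:=\frac1N\sum_if_{k(i)}(a_i,\theta_i),
\]
where $f_k$ is benefit net of cost and is nondecreasing in the action. A policy is \emph{blind} if it depends only on the agents' communities and on independent randomization.

\subsection{Two low dimensional problems}

A \emph{graphon intervention} $w$ gives each agent of community $k$ treatment $\theta$ independently with probability $w_k(\theta)$. In the corresponding graphon game, a profile is $(s_{k\theta})$, and $z_l$ gives mass $w_l(\theta)$ to $s_{l\theta}$. Let $s^w$ be its smallest equilibrium and set
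\[
V^0:=\sup_w\ \sum_{k,\theta}\pi_kw_k(\theta)f_k(s^w_{k\theta},\theta).
\]
A \emph{treated wave} is an upward wave from $\underline a$ in which each role $r$ has a treatment $\theta_r$ and is obedient for the payoff $U_k(\cdot,\cdot,\theta_r)$. Set
\[
V^+:=\max_{\text{treated waves}}\ \sum_k\pi_k\sum_{r\text{ role of }k}\alpha_rf_k(x^r,\theta_r).
\]
This is a finite dimensional convex program, and a linear program for bilateral payoffs.

Adding a subsidy $\eta$ to all payoffs gives values $V^0(\eta)$ and $V^+(\eta)$ that are nondecreasing in $\eta$. The next assumption therefore fails for at most countably many levels of a baseline subsidy.

\begin{assumption}[No critical ties]\label{ass:ties}
The functions $V^0(\eta)$ and $V^+(\eta)$ are continuous at $\eta=0$.
\end{assumption}

\subsection{The worst-case loss}

\begin{theorem}[Value of network data]\label{thm:value}
Suppose that Assumptions~\ref{ass:comp} and~\ref{ass:ties} hold, and fix $\delta>0$.
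\begin{enumerate}
\item[(a)] Some graphon intervention achieves $F\ge V^0-\delta$ with high probability along every sequence of $\varepsilon_N$-consistent networks with $\varepsilon_N\to0$ and $\max_{i,j}P_{ij}\to0$.
\item[(b)] For small $\varepsilon$, no assignment of treatments on an $\varepsilon$-consistent network achieves $F>V^++\delta$.
\item[(c)] There is a refinement of $W$ on whose sampled networks, with high probability, some assignment achieves $F\ge V^+-\delta$. On the same networks, every blind policy yields $F\le V^0+\delta$ with high probability.
\end{enumerate}
\end{theorem}

Thus, on networks with large degrees, the minimax regret of a blind planner is asymptotically $V^+-V^0$, and graphon interventions attain it. Network data have no first order value on any such network if and only if $V^+=V^0$.

\begin{example}[Seeding]
In Example~\ref{ex:thr}, let each adopter be worth $1$ and let each seed cost $c\ge1$. Random seeding triggers full adoption when the seeded fraction exceeds $q$, so $V^0=\max\{0,1-cq\}$. For $q<1/2$ a wave reaches full adoption with no seeds, so $V^+=1$. With $q=0.4$ and $c=3$, the graphon recommends doing nothing. Yet on some networks with the same ARD, an informed planner obtains full adoption at negligible cost.
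\end{example}

\section{Incomplete information}\label{sec:km}

\subsection{Robustness in the sense of Kajii and Morris}

Let $g=(g_k)$ be a $K$-player game with action sets $A_k$. Assume that it is supermodular: $g_k$ is supermodular in $a_k$ and has increasing differences in $(a_k,a_{-k})$. An \emph{$\varepsilon$-elaboration} of $g$ is a Bayesian game with countably many states, a common prior and bounded payoffs, in which with probability at least $1-\varepsilon$ every player $k$ knows that her payoff is $g_k$. A distribution over action profiles is \emph{robust to incomplete information} if, for every $\delta>0$ and all small $\varepsilon$, every $\varepsilon$-elaboration has an equilibrium whose action distribution is within $\delta$ of it.

The definitions and propositions of Section~\ref{sec:waves} do not use the fact that a link type has two seats, provided that $z_\sigma$ denotes the joint distribution of the actions in all other seats. We treat each player as a community and take one link type with one seat per player. A wave is then a distribution over increasing sequences of action profiles that satisfies the linear inequalities \eqref{eq:lp}.

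The profiles $\su$ and $\sd$ are nondecreasing in a subsidy $\eta$, so they have finitely many jumps. We call $g$ \emph{generic} if they are constant for $\eta$ near zero. Generic games are therefore dense among supermodular games. They also form an open set, because the payoff increments of a nearby game lie between those of $g$ with subsidies $-\eta$ and $\eta$.

\begin{theorem}[Incomplete information]\label{thm:km}
Let $g$ be a finite supermodular game. There is a constant $C$ such that every $\varepsilon$-elaboration has an equilibrium whose action profile lies in $[\sd,\su]$ with probability at least $1-C\varepsilon$. If $g$ is generic, a distribution is robust to incomplete information if and only if it is the point mass at a profile from which no nontrivial upward or downward wave starts.
\end{theorem}

Genericity can be dropped if an elaboration only requires players to know that their payoffs are within $\varepsilon$ of $g$. The proof is the same.

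\subsection{Monotone potentials}

Let $A_k=\{0,\dots,m_k\}$ and $\Delta_k(a,a_{-k}):=g_k(a,a_{-k})-g_k(a-1,a_{-k})$. The game has \emph{diminishing marginal returns} if $\Delta_k$ is nonincreasing in $a$. A profile $s$ is a \emph{monotone potential maximizer} if it is the unique maximizer of a function $v$ on profiles such that, for every player $k$ and every belief $z$ about the others,
\[
\max\argmax_{a\ge s_k}\E_zv(a,\cdot)\ \ge\ \min\argmax_{a\ge s_k}\E_zg_k(a,\cdot),
\]
and the same holds with all orders reversed. Morris and Ui (2005) proved that such a profile is robust to incomplete information in a supermodular game.

They also define a \emph{generalized potential}. This is a function $v$ on $\prod_k\mathcal X_k$, where $\mathcal X_k$ is a family of nonempty sets covering $A_k$. We need only one consequence of their definition. Take any belief about the others' sets and any way of selecting an action from each of these sets. Then some set that maximizes the expectation of $v$ contains a best response to the selected actions. If $v$ has a unique maximizer, the resulting prediction is the set of correlated equilibria supported on it.

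\begin{example}[Robustness without a potential]\label{ex:counter}
Player 1 has actions $\{0,1,2,3\}$, and players 2 and 3 have actions $\{0,1\}$. The payoff increments are
\begin{gather*}
\Delta_1(1,\cdot)=20a_2-9,\qquad\Delta_1(2,\cdot)=10a_2-9,\qquad\Delta_1(3,\cdot)=200a_3-180,\\
\Delta_2(1,\cdot)=\mathbf 1\{a_1=3\}-0.45,\qquad\Delta_3(1,\cdot)=\tfrac12\min\{a_1,2\}-0.7 .
\end{gather*}
The game is supermodular, and $(0,0,0)$ and $(3,1,1)$ are strict equilibria.
\end{example}

\begin{theorem}[Necessity of potentials]\label{thm:mp}\leavevmode
\begin{enumerate}
\item[(a)] In a generic supermodular game with diminishing marginal returns, a profile is robust to incomplete information if and only if it is a monotone potential maximizer.
\item[(b)] In Example~\ref{ex:counter}, and in every supermodular game close to it, $(0,0,0)$ is robust to incomplete information but is not a monotone potential maximizer. Moreover, if a generalized potential has a unique maximizer, that maximizer contains $(3,1,1)$.
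\end{enumerate}
\end{theorem}

A potential must also rule out contagions in which player 1 takes her first step without knowing what her next step will be. In an elaboration her type determines her whole path, so robustness does not require this.

\section{Conclusion}\label{sec:conc}

We determined which equilibrium predictions follow from aggregated relational data alone, and how much a planner can lose by relying on such data. The graphon approach remains useful without sampling or uniqueness, once graphon equilibria are supplemented by waves. The same object characterizes robustness to incomplete information in generic supermodular games.

Two questions remain. Our extremal networks may need a very large number of hidden blocks, and it would be useful to know how the conclusions change for networks with low dimensional geometry. We also do not characterize robustness in games that mix complements and substitutes arbitrarily.

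\appendix

\section{Waves and interaction systems}\label{app:tools}

Link types may have any number of seats in this appendix, except where networks are mentioned. Distances between distributions are in total variation. We use the standard facts that, under Assumption~\ref{ass:comp}, a smallest best response exists and is nondecreasing in $z$ (Topkis, 1998).

Let $p$ be a path and let $a\ge p_{t-1}$ with $a\not\ge p_t$. Then $p_{t-1}\le a\wedge p_t<p_t$. For $z\ge z'$, Assumption~\ref{ass:comp} gives
\begin{equation}\label{eq:step}
U_k(a\vee p_t,z)-U_k(a,z)\ \ge\ U_k(p_t,z')-U_k(a\wedge p_t,z').
\end{equation}
The right side is nonnegative if $z'=z^t(y)$ for an obedient view $y$ with path $p$.

\subsection{Properties of waves}

\begin{proof}[Proof of Proposition~\ref{prop:cert}]
Let $\Gamma_\sigma$ be the set of histories in which $\sigma$ moves. Regard a view with a nontrivial path as a vector in $\bigoplus_\sigma\R^{\Gamma_\sigma}$, equal to zero in the seats of other communities. Let $\mathcal K$ be the convex hull of all such views that are obedient. It is compact. Let $\mathcal L$ be the cone of vectors $(\rho_{e(\sigma)}|_{\Gamma_\sigma})_\sigma$, where the $\rho_e$ are nonnegative measures on nontrivial histories. It is finitely generated, hence closed.

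A nontrivial wave gives a point of $\mathcal K\cap\mathcal L$, by dropping the roles with trivial paths and normalizing. Conversely, take a point of $\mathcal K\cap\mathcal L$. Scale it so that each $\rho_e$ has mass at most one, and put the remaining mass on the trivial history. The part of $\rho_{e(\sigma)}$ outside $\Gamma_\sigma$ has the same mass for all $\sigma\in S_k$, so these parts form a multiple of a view with a trivial path. We obtain a nontrivial wave.

By strict separation, $\mathcal K\cap\mathcal L$ is empty if and only if some linear functional is nonpositive on $\mathcal L$ and at least one on $\mathcal K$. This is \eqref{eq:cert}.
\end{proof}

\begin{lemma}[Composition]\label{lem:compose}
Let $\rho$ and $\rho'$ be upward waves from $s$ and $s'$, and suppose that every role of $\rho$ ends weakly above $s'$. Then there is an upward wave from $s$ whose roles in each community are the pairs $(r,r')$, with weights $\alpha_r\alpha'_{r'}$ and endpoints $x^r\vee x^{r'}$. Consequently, for every $s$ there is a profile $\hat s$ such that some upward wave from $s$ ends at $\hat s$, and every role of every upward wave from $s$ ends weakly below $\hat s$.
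\end{lemma}

\begin{proof}
Draw $\gamma\sim\rho_e$ and $\gamma'\sim\rho'_e$ independently. Run $\gamma$. Then run $\gamma'$, joining each of its profiles with the last profile of $\gamma$ and deleting repetitions. Applying the same operation to $y^r_\sigma$ and $y^{r'}_\sigma$ gives a view, and the new distributions are the mixtures of these views with weights $\alpha_r\alpha'_{r'}$.

The steps from $\gamma$ remain obedient. A step from $\gamma'$ goes from $x^r\vee p_{t-1}$ to $x^r\vee p_t$, where $p$ is the path of $r'$, and its aggregate is at least $z^t(y^{r'})$. If $x^r\vee p_{t-1}\le b<x^r\vee p_t$, then $b\not\ge p_t$ and $b\vee p_t=x^r\vee p_t$. So \eqref{eq:step} with $a=b$ gives obedience.

For the last claim, the waves from $s$ form a nonempty compact set. Choose $\rho$ to maximize $\sum_k\sum_r\alpha_rh(x^r)$, which is linear in $\rho$. Composing it with any wave $\rho'$ from $s$ cannot increase this sum. Hence $x^{r'}\le x^r$ for all roles $r,r'$ of the same community. Taking $\rho'=\rho$ shows that $\rho$ ends at a single profile $\hat s$.
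\end{proof}

\begin{lemma}[Fronts meet]\label{lem:front}
There is a profile $s^\circ$ at which both an upward wave from $\underline a$ and a downward wave from $\overline a$ end.
\end{lemma}

\begin{proof}
Fix an integer $R$. Let $H=\sum_k|A_k|$ and $M=(H+1)(R+1)$, and let $\xi_\sigma$ be independent and uniform on $\{1,\dots,R\}$. Consider nondecreasing maps $x\mapsto s(x)$ from the integers to profiles, with $s(x)=\underline a$ for $x\le0$ and $s(x)=\overline a$ for $x>M$. Let $z_\sigma(x)$ be the joint distribution of $s_{k(\tau)}(x+\xi_\tau-\xi_\sigma)$ over the other seats $\tau$ of $e(\sigma)$. Replacing $s_k(x)$ by the smallest best response to $z(x)$, for $1\le x\le M$, is an order preserving map of this finite lattice into itself. Take a fixed point. It changes value at most $H$ times, so it equals some constant $s^\circ$ on an interval $[x_0,x_0+R]\subseteq[1,M]$.

As an integer $T$ increases, let seat $\sigma$ play $s_{k(\sigma)}(\min\{T+\xi_\sigma,x_0\})$, and order simultaneous steps by a fixed rule. This defines a random history of each type, in which all seats of community $k$ follow one path from $\underline a_k$ to $s_k^\circ$. Consider the step of $\sigma$ into $s_k(x)$, where $1\le x\le x_0$. Since $x+\xi_\tau-\xi_\sigma\le x_0+R$, another seat $\tau$ is then playing $s_{k(\tau)}(x+\xi_\tau-\xi_\sigma)$, unless it has a simultaneous step. That event has probability at most $H/R$. So the aggregate at this step is within $O(1/R)$ of $z(x)$, to which $s_k(x)$ is a best response.

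In the same way, letting $T$ decrease in $s_{k(\sigma)}(\max\{T+\xi_\sigma,x_0+R\})$ gives downward histories from $\overline a$ to $s^\circ$. Let $R\to\infty$ along a subsequence on which $s^\circ$ and the paths are constant and the distributions converge. By continuity of $U_k$, the limits are waves.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ext}]
Let $\su$ be the profile $\hat s$ of Lemma~\ref{lem:compose} for $s=\underline a$, and let $\rho$ be a wave from $\underline a$ that ends there. Composing $\rho$ with a nontrivial wave from $\su$ would contradict the definition of $\hat s$. If no nontrivial upward wave starts from $s$, compose the trivial wave from $s$ with $\rho$. The result ends at $s\vee\su$, so $s\ge\su$. The claims on $\sd$ are symmetric, and Lemma~\ref{lem:front} gives $\sd\le s^\circ\le\su$.

Let $z$ be the aggregate generated by $\su$. Suppose that some $c>\su_k$ has $U_k(c,z)\ge U_k(\su_k,z)$, and take a minimal such $c$. The view with path $(\su_k,c)$ in which no other seat moves is obedient. It lies in the set $\mathcal K\cap\mathcal L$ from the proof of Proposition~\ref{prop:cert}, a contradiction. Hence $U_k(\su_k,z)\ge U_k(a\vee\su_k,z)$ for every $a$. Along the path $p$ of any role of $\rho$, \eqref{eq:step} gives $U_k(a\vee p_t,z)\ge U_k(a\vee p_{t-1},z)$. Therefore $U_k(a\vee\su_k,z)\ge U_k(a,z)$, and $\su$ is a graphon equilibrium. The same holds for $\sd$.
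\end{proof}

\subsection{From networks to waves}

An \emph{interaction system} has countably many agents, each with a community and a weight $\mu(i)>0$, with finite total weight. For each link type $e$ it has a finite measure $\nu_e$ on the ways of filling the seats of $e$ with distinct agents of the right communities. Let $\mu_\sigma$ be the marginal of $\nu_{e(\sigma)}$ on seat $\sigma$. The \emph{imbalance} is
\[
I:=\sum_\sigma\ \sum_{i:k(i)=k(\sigma)}|\mu_\sigma(i)-\mu(i)|.
\]
Given actions $a$, the aggregate $z_{i\sigma}(a)$ is the distribution of the actions in the other seats, conditional on $i$ filling $\sigma$. Call $i$ \emph{deficient} if $\mu_\sigma(i)=0$ for some $\sigma\in S_{k(i)}$. Deficient agents have total weight at most $I$.

A network defines a system by
\begin{equation}\label{eq:system}
\mu(i)=\frac1{N\pi_{k(i)}},\qquad\nu_{\{k,l\}}(i,j)=\frac{P_{ij}}{N\pi_k\pi_lW_{kl}}\quad\text{for }k(i)=k,\ k(j)=l .
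\end{equation}
Then $\mu_\sigma(i)=\mu(i)d_{il}/D_{kl}$. So $I=O(\varepsilon)$ for an $\varepsilon$-consistent network, and the two notions of aggregate agree for agents who are not deficient.

Suppose that the agents start from $s$ and raise their actions one at a time. Every filling of a link type then traces a history. For a nondeficient agent $i$, let $y_{i\sigma}$ be the distribution of this history conditional on $i$ filling $\sigma$. Then $y_i$ is a view, and $z^t(y_i)$ is the aggregate of $i$ at her $t$-th step. Moreover, the image of $\nu_e$ under the history map equals
\begin{equation}\label{eq:balance}
\sum_i\mu_\sigma(i)\,y_{i\sigma}\qquad\text{for each seat }\sigma\in e .
\end{equation}
In this sum $y_{i\sigma}$ is defined in the same way for deficient agents, and is set to zero if $\mu_\sigma(i)=0$.

\begin{lemma}[Containment]\label{lem:contain}
Suppose that no nontrivial upward wave starts from $s$. There are constants $\eta_0,C>0$ with the following property. For every system and every set $B$ of agents that contains the deficient ones, there are actions $a^+_i\ge s_{k(i)}$ such that:
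\begin{enumerate}
\item[(i)] agents in $B$ have their highest action, and $\mu\{i:a_i^+\ne s_{k(i)}\}\le C(\mu(B)+I)$;
\item[(ii)] for $i\notin B$, $a\le a^+$ and $c\not\le a_i^+$, we have $U_{k(i)}(c\wedge a_i^+,z_i(a))\ge U_{k(i)}(c,z_i(a))+\eta_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\phi$ from Proposition~\ref{prop:cert}. By compactness there is $\eta_0>0$ such that $\langle\phi,y\rangle\ge1/2$ for every view with a nontrivial path that satisfies \eqref{eq:obey} up to an error $\eta_0$.

Start from $s$ and visit the agents in a sequence in which each appears infinitely often. An agent in $B$ moves to her highest action. Any other agent, at action $a_i$ and aggregate $z$, moves to some $c>a_i$ with $U(c,z)>U(b,z)-\eta_0$ for all $a_i\le b<c$, if such a $c$ exists. Each agent moves finitely often. Let $a^+$ be the limit.

Aggregates converge and the condition for moving is strict, so no agent outside $B$ can move at $a^+$. Thus for each $c>a_i^+$, some $b$ with $a_i^+\le b<c$ is better than $c$ by at least $\eta_0$. By induction, $a_i^+$ is better than every $c>a_i^+$ by at least $\eta_0$. Now (ii) follows from
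\[
U(c\wedge a_i^+,z_i(a))-U(c,z_i(a))\ge U(a_i^+,z_i(a^+))-U(c\vee a_i^+,z_i(a^+)).
\]

Integrate the first inequality of \eqref{eq:cert} against $\nu_e$, sum over $e$, and use \eqref{eq:balance}. This gives $\sum_\sigma\sum_i\mu_\sigma(i)\E_{y_{i\sigma}}\phi_\sigma\le0$, and hence
\[
\sum_i\mu(i)\langle\phi,y_i\rangle\le\|\phi\|_\infty I .
\]
We have $\langle\phi,y_i\rangle\ge1/2$ for movers outside $B$, and $\langle\phi,y_i\rangle=0$ for agents who do not move. On $B$ this quantity is bounded below by a constant. This proves (i).
\end{proof}

\subsection{From waves to networks}

\begin{lemma}[Jakobsen, 2015; see Jakobsen et al., 2016, Section 4]\label{lem:time}
For every $L$ and $\delta'>0$ there are bounded, positive integer valued random variables $\xi_1<\dots<\xi_L$ such that any two subsequences of the same length have distributions within $\delta'$ of each other.
\end{lemma}

A \emph{block} $\beta$ is a role $r$ together with a date for each step of its path, increasing along the path. Its \emph{scheduled action} $a^T_\beta$ is the action it reaches after all steps with dates at most $T$. In the next lemma, two seats of the same community may be filled by the same block.

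\begin{lemma}[Realization]\label{lem:real}
For every upward wave from $\underline a$ and every $\delta>0$, there is a finite system of blocks with zero imbalance and the following properties. The blocks with role $r$ have total weight $\alpha_r$. There is a set $B$ with $\mu(B)\le\delta$ such that, whenever a block $\beta\notin B$ with role $r$ takes its $t$-th step at date $T$, the aggregate $z_\beta(a^{T-1})$ is within $\delta$ of $z^t(y^r)$ in every seat.
\end{lemma}

\begin{proof}
Let $L$ bound the number of steps in a history and let $S$ be the total number of seats. Take $\xi$ from Lemma~\ref{lem:time} with $\delta'=\delta^2/S^2$, and let $\Lambda_m$ be the distribution of $(\xi_1,\dots,\xi_m)$.

To define $\nu_e$, draw $\gamma\sim\rho_e$. Given $\gamma$, let each seat $\sigma$ independently draw role $r$ with probability $\alpha_ry^r_\sigma(\gamma)/\rho_e(\gamma)$. Then $\sigma$ has role $r$ with probability $\alpha_r$, and given this role $\gamma$ has distribution $y^r_\sigma$. Draw $\xi$ independently, and give the $j$-th step of $\gamma$ the date $\xi_j$.

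Given $\gamma$ and the roles, the dates of a seat with $m$ steps have a distribution within $\delta'$ of $\Lambda_m$. By maximal coupling we can alter them, with probability at most $\delta'$, so that their conditional distribution is exactly $\Lambda_m$. Do this for every seat, and fill the seat with the resulting block.

Every seat of community $k$ now has the same marginal $\mu$: the role has distribution $\alpha$ and the dates have distribution $\Lambda_m$. Conditional on the block in seat $\sigma$, the history still has distribution $y^r_\sigma$. If no dates were altered, the schedules of the seats trace exactly $\gamma$. An alteration has probability at most $S\delta'$. Let $B$ be the set of blocks for which, in some seat, its conditional probability exceeds $\delta$. Markov's inequality gives $\mu(B)\le S^2\delta'/\delta=\delta$, and the blocks outside $B$ have the stated property.
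\end{proof}

For networks, this system defines a refinement of $W$. For blocks $\beta$ of $k$ and $\beta'$ of $l$, set
\begin{equation}\label{eq:refine}
\pi'_\beta=\pi_k\mu(\beta),\qquad W'_{\beta\beta'}=W_{kl}\,\frac{\nu_{\{k,l\}}(\beta,\beta')}{\mu(\beta)\mu(\beta')} .
\end{equation}
Here $\nu_{\{k,k\}}$ is first symmetrized, and $W'_{\beta\beta'}=0$ if $W_{kl}=0$. In a sampled network, the number of neighbors in $\beta'$ of an agent in $\beta$ is binomial with mean $(N-1)\kappa_NW'_{\beta\beta'}\pi'_{\beta'}$. By Chernoff's bound and a union bound, with high probability all these counts are within $o(\kappa_NN)$ of their means. The network is then $o(1)$-consistent. At each scheduled profile, the aggregate of each agent is within $o(1)$ of that of her block. For links within a community this refers to the average over the two seats, which is all that enters $U_k$.

\begin{lemma}[Forcing]\label{lem:force}
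Take an upward wave from $\underline a$ for which all inequalities \eqref{eq:obey} are strict, and apply Lemma~\ref{lem:real} with $\delta$ small enough. Make the highest action strictly dominant in $B$. Give every other block the payoff for which its role is obedient. Then, with high probability, every equilibrium of the game sampled from \eqref{eq:refine} has each agent play at least the endpoint of her role. In the setting of Section~\ref{sec:km}, the same conclusion holds in the Bayesian game with the blocks as types and prior $\nu_e$.
\end{lemma}

\begin{proof}
We show by induction on $T$ that in any equilibrium all agents play at least $a^T$. This is clear for $T=0$ and for agents in $B$. Consider an agent outside $B$ whose $t$-th step has date $T$. By induction she only uses actions $a\ge p_{t-1}$, and her aggregate is surely at least its value $z'$ at $a^{T-1}$. This value is within $2\delta$ of $z^t(y^r)$. For small $\delta$, the right side of \eqref{eq:step} is therefore positive. So any such action with $a\not\ge p_t$ is strictly worse than $a\vee p_t$ and is not played.
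\end{proof}

\section{Omitted proofs}\label{app:proofs}

\subsection{Section~\ref{sec:main}: Omitted proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) Use the system \eqref{eq:system}, and let $B$ consist of the exceptional and the deficient agents. Then $\mu(B)+I=O(\varepsilon)$. Apply Lemma~\ref{lem:contain} at $\su$, and its order reversed version at $\sd$, with a common $\eta_0$. We obtain actions $a^-_i\le\sd_{k(i)}\le\su_{k(i)}\le a_i^+$, where the outer inequalities are equalities for all but $O(\varepsilon N)$ agents.

Restrict each agent to $[a_i^-,a_i^+]$ and take a Nash equilibrium of the restricted game. Agents in $B$ are unrestricted. If $2\varepsilon<\eta_0$, property (ii) shows that no action outside her interval is a best response for any other agent. So the equilibrium is an equilibrium of the original game. For $2\varepsilon\ge\eta_0$ the claim is trivial once $C\ge2/\eta_0$.

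(b) Take an upward wave from $\underline a$ that ends at $\su$. Add a subsidy $\eta>0$ with $\eta\max|h|\le\varepsilon$, which makes all inequalities \eqref{eq:obey} strict. Apply Lemma~\ref{lem:force} with $\delta<\varepsilon$, giving payoff $h$ to the agents in $B$. The statement for $\sd$ is symmetric.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:robust}]
If $\sd=s=\su$, then $s$ is robust by part (a), and no nontrivial wave starts from it by Proposition~\ref{prop:ext}. If $s$ is robust, part (b) gives $\su\le s\le\sd$. If no nontrivial wave starts from $s$, Proposition~\ref{prop:ext} gives the same inequalities. Since $\sd\le\su$, they are equalities.
\end{proof}

\subsection{Section~\ref{sec:ext}: Omitted proofs}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
For $\omega$ the reciprocal of an integer, let $G^\pm_\omega$ be the graphon game with actions $\{0,\omega,\dots,1\}^n$ and payoffs $-\|a-(\br_k(\bar z)\pm2\omega)\|_2^2$, where scalars are added to each coordinate. Both games satisfy Assumption~\ref{ass:comp}. Let $\su_\omega$ be the profile $\su$ of $G^+_\omega$, and let $\sd_\omega$ be the profile $\sd$ of $G^-_\omega$. Up to a function of $z$, the game $G^+_\omega$ is $G^-_\omega$ with a positive subsidy. Hence $\sd_\omega\le\su_\omega$.

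\emph{Containment.} Take an $\varepsilon$-consistent game with $\varepsilon\le\omega$. Apply Lemma~\ref{lem:contain} to $G^+_\omega$ at $\su_\omega$, with $B$ as in the proof of Theorem~\ref{thm:main}. For $i\notin B$, raising one coordinate of $a_i^+$ by $\omega$ is unprofitable. So each coordinate of $a_i^+$ either equals $1$ or exceeds that of $\br_{k(i)}(\bar z_i(a^+))$ by at least $\omega$. Thus the true best response of $i$ to any $a\le a^+$ is at most $a_i^+$. The game $G^-_\omega$ gives $a^-$ in the same way. By Brouwer's theorem there is an equilibrium in $[a^-,a^+]$. In it, all but $C_\omega\varepsilon N$ agents play in $[\sd_\omega,\su_\omega]$.

\emph{Forcing.} Take a wave of $G^+_\omega$ from $\underline a$ that ends at $\su_\omega$. By \eqref{eq:obey}, a coordinate raised at step $t$ ends at most $5\omega/2$ above the corresponding coordinate of $\br_k(\bar z^t)$. Apply Lemma~\ref{lem:real} with a small enough error and sample from \eqref{eq:refine}. Give agents in $B$ the constant best response $1$, and the others $\min\{1,\br_k+3\omega\}$. With high probability this game is $3\omega$-consistent, and the induction of Lemma~\ref{lem:force} shows that all its equilibria are at least $\su_\omega$.

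Comparing the two statements gives $\su_{\omega'}\le\su_\omega$ for each fixed $\omega$ and all small $\omega'$. Hence $\su_\omega$ converges as $\omega\to0$, and by symmetry so does $\sd_\omega$. The limits $\su$ and $\sd$ satisfy (a) and (b). They are graphon equilibria, because an equilibrium of $G^\pm_\omega$ is within $3\omega$ of its own best response under $\br$.

(c) First consider a finite scalar game with payoffs $a\bar z-C_k(a)$, for arbitrary functions $C_k$, and define $\Phi$ by the first formula in \eqref{eq:pot}. Take an upward or downward wave from $s$ that ends at $s'$. Add the inequalities \eqref{eq:obey} with $b=p_{t-1}$ over all steps, using weights $\pi_k\alpha_r$. On each link the bilinear terms telescope to the change in the product of the two actions. We obtain $\Phi(s')\ge\Phi(s)$.

Let $s^*$ be maximal among the maximizers of $\Phi$. By this inequality and Lemma~\ref{lem:compose}, no nontrivial upward wave starts from $s^*$, so $\su\le s^*$. Apply Lemma~\ref{lem:front} to the game restricted to $[\su,s^*]$. The upward wave must be trivial, so a downward wave from $s^*$ ends at $\su$. Hence $\su$ maximizes $\Phi$.

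In $G^+_\omega$, an upward step into $a$ is obedient if and only if $\bar z\ge c_k(a-5\omega/2)$. So $G^+_\omega$ has the same upward waves as the game with payoffs $a\bar z-C_k^\omega(a)$, where
\[
C_k^\omega(a)=\omega\sum_{j=1}^{a/\omega}c_k(j\omega-5\omega/2).
\]
Thus $\su_\omega$ maximizes the corresponding potential on the grid. Since $c_k$ is bounded and monotone, $C^\omega_k-C_k\to0$ uniformly on the grid. Hence $\su$ maximizes $\Phi$. The argument for $\sd$ uses the upper inverse of $\br_k$, which equals $c_k$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:subs}]
Exchanging the two sides turns upward waves of the doubled game into downward waves. So its profile $\sd$ assigns $s^-$ to the positive side, and $s^-\le s^+$.

Given an $\varepsilon$-consistent network, make two copies $(i,\pm)$ of each agent and link $(i,+)$ to $(j,-)$ with weight $P_{ij}$. This network is $\varepsilon$-consistent for the doubled game. Apply Lemma~\ref{lem:contain}, with both copies of each exceptional or deficient agent in $B$. Let $a_i^+$ and $a_i^-$ be the resulting actions of the two copies. In the original order, $a_i^-\le s^-_{k(i)}\le s^+_{k(i)}\le a_i^+$. Property (ii) for the two copies shows that, for small $\varepsilon$, the box $[a^-,a^+]$ contains all best responses to beliefs supported on it. We conclude as in Theorem~\ref{thm:main}(a).

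A refinement of the doubled graphon is a refinement of $W$. So Theorem~\ref{thm:main}(b) for the doubled game gives the second claim.
\end{proof}

\subsection{Section~\ref{sec:int}: Omitted proofs}

\begin{proof}[Proof of Theorem~\ref{thm:value}]
(a) Choose $w$ with value above $V^0-\delta/2$. The weight that $i$ puts on members of $l$ with treatment $\theta$ has mean $d_{il}w_l(\theta)$ and variance at most $d_{il}\max P$. So, with high probability, it equals $D_{kl}w_l(\theta)+o(1)$ for all but $o(N)$ agents.

Iterating smallest best responses in the graphon game from the lowest profile gives $s^{(0)},s^{(1)},\dots$, which reaches $s^w$ in finitely many rounds. Let $a$ be the smallest equilibrium on the network. Suppose that $a_j\ge s^{(m)}_{k(j)\theta_j}$ outside a set $J$ of $o(N)$ agents. By symmetry and consistency, $\sum_i\sum_{j\in J}P_{ij}=\sum_{j\in J}\sum_ld_{jl}=o(N)$. So all but $o(N)$ agents have an aggregate that dominates one within $o(1)$ of the aggregate of $s^{(m)}$. Since action sets are finite, every best response to an aggregate sufficiently near $z$ is a best response to $z$. These agents therefore play at least $s^{(m+1)}$. By induction, all but $o(N)$ agents play at least $s^w$, and the claim follows from the monotonicity of $f_k$.

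(b) Take $\varepsilon$-consistent networks and assignments with $\varepsilon\to0$. Starting from $\underline a$, let agents switch one at a time to their smallest best response. Actions increase and converge to the smallest equilibrium. The view $y_i$ of each nondeficient agent is obedient for her treatment.

For each $k$, the pairs consisting of a view obedient for some $\theta$ and the number $f_k(\text{endpoint},\theta)$ form a compact set. The $\mu$-weighted sum of these pairs over community $k$ is within $O(\varepsilon)$ of its convex hull. By \eqref{eq:balance}, the sums for the two seats of a link type agree up to $O(\varepsilon)$. So every limit point is a treated wave whose value is the limit of $F$. Hence $\limsup F\le V^+$.

(c) Choose $\eta>0$ with $V^+(-\eta)>V^+-\delta/2$ and $V^0(\eta)<V^0+\delta/2$. An optimal treated wave for the subsidy $-\eta$ is strictly obedient without the subsidy. Apply Lemma~\ref{lem:force}, seeding the blocks in $B$ and giving every other block the treatment of its role. If $\mu(B)$ is small enough, then $F\ge V^+-\delta$ with high probability.

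Now take a blind policy, and condition on the communities and the treatments. Let $w$ be the empirical treatment frequencies. Given the block of $i$, her links to the other members of $l$ are independent with probability $\kappa_NW_{kl}$, because $W'$ refines $W$. By Chernoff's bound, with high probability every agent puts weight $D_{kl}w_l(\theta)+o(1)$ on the members of $l$ with treatment $\theta$.

Let $s$ be the smallest graphon equilibrium for $w$ with subsidy $\eta$, and let $z$ be its aggregate. For $c\not\le s_{k\theta}$,
\[
U_k(c\wedge s_{k\theta},z,\theta)-U_k(c,z,\theta)\ge U_k(s_{k\theta},z,\theta)-U_k(c\vee s_{k\theta},z,\theta)\ge\eta\,[h(c\vee s_{k\theta})-h(s_{k\theta})].
\]
The right side is bounded away from zero. By uniform continuity, for large $N$ all best responses to the network profile $(s_{k(i)\theta_i})_i$ lie below that profile. Hence so does the smallest equilibrium, and $F\le V^0(\eta)+o(1)$.
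\end{proof}

\subsection{Section~\ref{sec:km}: Omitted proofs}

\begin{proof}[Proof of Theorem~\ref{thm:km}]
An elaboration is a system with zero imbalance. Its agents are the types of positive probability, and $\nu_e$ is the prior over type profiles. The set $B$ of types who do not know that their payoff is $g_k$ has weight at most $K\varepsilon$. Build the box $[a^-,a^+]$ as in Theorem~\ref{thm:main}(a). The restricted game has an equilibrium by the Kakutani--Fan--Glicksberg theorem, since types are countable and payoffs are bounded. By Lemma~\ref{lem:contain} it is an equilibrium of the elaboration and has the stated property. In particular, a profile from which no nontrivial wave starts is robust.

If $g$ is generic, then for small $\eta>0$ the game with subsidy $-\eta$ has an upward wave from $\underline a$ that ends at $\su$. This wave is strictly obedient for $g$. For every $\varepsilon$, Lemma~\ref{lem:force} then gives an $\varepsilon$-elaboration all of whose equilibria lie above $\su$. Symmetrically, there is one all of whose equilibria lie below $\sd$. So a robust distribution is supported on $\{s:\su\le s\le\sd\}$, and Proposition~\ref{prop:ext} completes the proof.
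\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mp}(a)]
Sufficiency is the theorem of Morris and Ui (2005). For necessity, let $s$ be robust, so that no nontrivial wave starts from it.

Call an upward history from $s$ \emph{unitary} if all its steps have size one. Call a distribution over unitary histories a \emph{pooled wave} if, for all $k$ and $a>s_k$,
\[
\E\big[\mathbf 1\{k\text{ steps into }a\}\,\Delta_k(a,\text{the others' actions at that step})\big]\ge0 .
\]
The composition in Lemma~\ref{lem:compose} preserves pooled waves. Indeed, a step of the second history into $a$ is retained exactly when $k$ ends below $a$ in the first history. This event is independent of the second history, and joining only raises the others' actions. By the maximization in that lemma, if there were a nontrivial pooled wave, there would be one with a deterministic endpoint. Each player would then have a single path, so it would be a nontrivial wave. Hence all pooled waves are trivial.

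By Ville's theorem of the alternative, there are weights $\lambda_k(a)\ge0$ such that the sum of $\lambda_k(a)\Delta_k(a,\cdot)$ over the steps of any nontrivial unitary history is negative. For a profile $x\ge s$, let $v^+(x)$ be the largest such sum among unitary histories that end at $x$. Then $v^+(s)=0$ and $v^+<0$ elsewhere. Appending one step shows that
\begin{equation}\label{eq:local}
v^+(a,x_{-k})-v^+(a-1,x_{-k})\ge\lambda_k(a)\Delta_k(a,x_{-k})\qquad\text{for }a>s_k .
\end{equation}
Define $v^-$ below $s$ symmetrically, and set $v(x)=v^+(x\vee s)+v^-(x\wedge s)$. Then $s$ is the unique maximizer of $v$. By increasing differences, $v$ satisfies \eqref{eq:local} for all $x_{-k}$.

Let $c$ be the smallest maximizer of $\E_zg_k$ on $\{a\ge s_k\}$. Diminishing marginal returns give $\E_z\Delta_k(a,\cdot)>0$ for $s_k<a\le c$. So $\E_zv$ is nondecreasing on $[s_k,c]$, and its largest maximizer on $\{a\ge s_k\}$ is at least $c$. The condition below $s_k$ is symmetric.
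\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mp}(b)]
\emph{Robustness.} Suppose that a nontrivial upward wave starts from $(0,0,0)$. By Lemma~\ref{lem:compose} we may assume that it ends at a single profile. Conditional on the path of player 1, obedience implies the following.
\begin{itemize}
\item A step into $1$ is preceded by the move of player 2 with probability at least $0.45$.
\item A step into $2$ is preceded by the move of player 2 with probability at least $0.9$.
\item A step into $3$ is preceded by the move of player 3 with probability at least $0.9$.
\end{itemize}
Player 2 can move only if player 1 reaches $3$, and player 3 can move only if player 1 moves. It follows that player 1 ends at $3$ and that player 3 moves.

Let $Y$ be the value of $\frac12\min\{a_1,2\}$ when player 3 moves. Her obedience requires $\E Y\ge0.7$. If player 2 did not move, the path of player 1 would be $(0,3)$ and $\E Y\le0.1$. So player 2 moves. Let $X$ indicate that he moves after player 1 has reached $3$. His obedience requires $\E X\ge0.45$. The three implications above give these conditional bounds:
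\[
\begin{array}{c|ccc}
\text{path of player 1}&\text{visits }2&(0,1,3)&(0,3)\\\hline
\E[X\mid\text{path}]\le&0.1&0.55&1\\
\E[Y\mid\text{path}]\le&1&0.55&0.1
\end{array}
\]
Hence $\E X+\E Y\le1.1<1.15$, a contradiction. By the first part of Theorem~\ref{thm:km}, $(0,0,0)$ is robust.

\emph{No potential.} Both kinds of potential provide finite sets $\mathcal X_k$, maps $\chi_k:\mathcal X_k\to A_k$, and a function $v$ on $\prod_k\mathcal X_k$ with a unique maximizer $o$, such that:
\begin{quote}
$(\dagger)$ for every belief on $\mathcal X_{-k}$, some maximizer $x$ of the expectation of $v$ has $\chi_k(x)$ at least the smallest best response to the image of that belief under $\chi$.
\end{quote}
For a monotone potential maximized at $(0,0,0)$, take $\chi$ to be the identity. For a generalized potential, let $\chi_k$ select the largest action of a set. It suffices to show that $\chi(o)=(3,1,1)$.

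Consider the two sequences
\begin{align*}
&o\to(o_1,b,o_3)\to(x,b,o_3)\to(x',b,o_3)\to(x',b,c),\\
&o\to(x,o_2,o_3)\to(x,o_2,c)\to(x'',o_2,c)\to(x'',b,c).
\end{align*}
Let five auxiliary players choose $x,x',x'',b,c$, subject to their images under $\chi$ being at least $1,2,3,1,1$ respectively. Each receives the sum of the increments of $v$ at the arrows that introduce her variable. Take a mixed Nash equilibrium of this finite game.

Each auxiliary player maximizes the expectation of $v$ under a belief about the other two coordinates. The image of that belief dominates the distribution shown below, to which the required action is the unique best response in $g$.
\[
\begin{array}{c|l|c}
\text{variable}&\text{distribution}&\text{best response}\\\hline
x&(a_2,a_3)\text{ uniform on }\{(1,0),(0,0)\}&1\\
x'&(a_2,a_3)=(1,0)&2\\
x''&(a_2,a_3)=(0,1)&3\\
b&(a_1,a_3)\text{ uniform on }\{(0,0),(3,1)\}&1\\
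c&(a_1,a_2)\text{ uniform on }\{(2,1),(1,0)\}&1
\end{array}
\]
By $(\dagger)$, each constrained maximum is therefore an unconstrained maximum. The value being replaced is either a coordinate of $o$ or the variable $x$, which is independent of $b$ and $c$. So each auxiliary player has a nonnegative expected payoff. Adding these payoffs gives
\[
\E v(x',b,c)+\E v(x'',b,c)\ge2v(o).
\]
Since $o$ is the unique maximizer, $(x'',b,c)=o$ almost surely. Hence $\chi(o)=(3,1,1)$.

Both parts of the argument have strict slack, so they apply to all nearby supermodular games.
\end{proof}

\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Akbarpour, M., Malladi, S., and Saberi, A. (2018). Diffusion, seeding, and the value of network information. \emph{ACM Conference on Economics and Computation}.

Breza, E., Chandrasekhar, A. G., McCormick, T. H., and Pan, M. (2020). Using aggregated relational data to feasibly identify network structure without network data. \emph{American Economic Review}, 110:2454--2484.

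Frankel, D. M., Morris, S., and Pauzner, A. (2003). Equilibrium selection in global games with strategic complementarities. \emph{Journal of Economic Theory}, 108:1--44.

Galeotti, A., Golub, B., and Goyal, S. (2020). Targeting interventions in networks. \emph{Econometrica}, 88:2445--2471.

Gossner, O. and Veiel, R. Information design for rationalizability. Working paper.

Jakobsen, S. K. (2015). A numbers-on-foreheads game. \emph{Mathematical Foundations of Computer Science}.

Jakobsen, S. K., S{\o}rensen, T. B., and Conitzer, V. (2016). Timeability of extensive-form games. \emph{Innovations in Theoretical Computer Science}. arXiv:1502.03430.

Kajii, A. and Morris, S. (1997). The robustness of equilibria to incomplete information. \emph{Econometrica}, 65:1283--1309.

Klopp, O. and Noskov, F. (2025). Low-rank graphon estimation: Theory and applications to graphon games. arXiv:2503.09299.

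Morris, S. (1997). Interaction games: A unified analysis of incomplete information, local interaction, and random matching. Santa Fe Institute working paper.

Morris, S. (2000). Contagion. \emph{Review of Economic Studies}, 67:57--78.

Morris, S., Oyama, D., and Takahashi, S. (2023). Strict robustness to incomplete information. \emph{Japanese Economic Review}, 74.

Morris, S., Oyama, D., and Takahashi, S. (2024). Implementation via information design in binary-action supermodular games. \emph{Econometrica}, 92:775--813.

Morris, S. and Ui, T. (2005). Generalized potentials and robust sets of equilibria. \emph{Journal of Economic Theory}, 124:45--78.

Neuman, E. and Tuschmann, S. (2026). Stochastic games on large sparse graphs. arXiv:2602.15557.

Otsuka, M. (2025). Graphon games and an idealized limit of large network games. arXiv:2504.01944.

Oyama, D. and Takahashi, S. (2015). Contagion and uninvadability in local interaction games: The bilingual game and general supermodular games. \emph{Journal of Economic Theory}, 157:100--127.

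Oyama, D. and Takahashi, S. (2020). Generalized belief operator and robustness in binary-action supermodular games. \emph{Econometrica}, 88:693--726.

Oyama, D. and Takahashi, S. (2024). Robustness in binary-action supermodular games revisited. Working paper.

Parise, F. and Ozdaglar, A. (2023). Graphon games: A statistical framework for network games and interventions. \emph{Econometrica}, 91:191--225. arXiv:1802.00080.

P\k{e}ski, M. (2021). Fuzzy conventions. arXiv:2108.13474.

Rokade, K. and Parise, F. (2023). Graphon games with multiple equilibria: Analysis and computation. \emph{ACM Conference on Economics and Computation}.

Topkis, D. M. (1998). \emph{Supermodularity and Complementarity}. Princeton University Press.

Veiel, R. (2025). \emph{Essays on Information Economics}. PhD thesis, Massachusetts Institute of Technology.

\endgroup
\end{document}
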